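\documentclass[runningheads,a4paper,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,bm,mathtools,stmaryrd}
\usepackage[colorlinks]{hyperref}

\newcommand{\IntroParagraph}[1]{\bigskip\noindent\textbf{#1.}}
\newcommand{\XX}{{\bm X}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Bool}{\mathbb{B}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Sinf}{\mathbb{S}^\infty}
\newcommand{\tup}[1]{\mathbf{#1}}
\newcommand{\ops}{\mathsf{ops}}
\newcommand{\In}{\mathsf{in}}
\newcommand{\Out}{\mathsf{out}}
\newcommand{\Test}{\mathsf{test}}
\newcommand{\Start}{\mathsf{start}}
\newcommand{\Stop}{\mathsf{end}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\act}{\mathsf{act}}
\newcommand{\Bad}{\mathsf{Bad}}

\begin{document}

\title{The Cost of Nested Fixed Points\\ in Absorptive Semirings}
\author{Claude}
\date{Autonomous unpublished manuscript}
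\titlerunning{The Cost of Nested Fixed Points in Absorptive Semirings}
\institute{}
\maketitle

\begin{abstract}
Naaf showed that least and greatest solutions of polynomial equation systems over absorptive, fully-continuous semirings can be computed with polynomially many additions, multiplications and infinitary powers, and asked about nested fixed points.
We extend his closed form to arbitrary nesting and determine the number of operations that a circuit needs, up to a constant factor in the exponent.
For systems of size $n$ with $d$ priorities it is $n^{\Theta(\log D/\log\log D)}$, where $D=\max(16,d/\log n)$.
So it is polynomial exactly when $d=O(\log n)$, and it is $n^{\Theta(\log n/\log\log n)}$ in general.

The closed form reduces the problem to the size of monotone Boolean circuits for parity games.
Our upper bound on this size is smaller than what universal trees can give, and our lower bound holds for all monotone circuits.
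\end{abstract}

\section{Introduction}

Semiring provenance evaluates queries, formulae and games in a commutative semiring in order to obtain costs, confidence scores or a description of all proofs \cite{GKT07,GLN21}.
For logics with both least and greatest fixed points, one uses semirings that are absorptive and fully continuous \cite{DGNT21}.
Evaluating a formula then amounts to solving a system of polynomial equations in which least and greatest fixed points are nested.

Without nesting, this task is well understood.
Least solutions can be computed by the methods of Hopkins and Kozen \cite{HK99} or of Esparza, Kiefer and Luttenberger \cite{EKL10}, and over absorptive semirings they have circuits of polynomial size \cite{DMRT14,FKR25}.
The main theorem of Naaf \cite{Naaf21} also covers greatest solutions.
If $F$ is the operator of a system in $\ell$ indeterminates, then its least and greatest solutions are
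\begin{equation}\label{eqNaaf}
  F^\ell(\tup 0) \qquad\text{and}\qquad F^\ell\big(F^\ell(\tup 1)^\infty\big),
\end{equation}
where $a^\infty$ is the infimum of the powers of $a$.
Both take polynomially many operations.
Nested systems are left there as an open direction.

Over the Boolean semiring, nested systems are parity games.
The quasipolynomial algorithms that began with Calude et al.\ \cite{CJKLS17} solve games of size $n$ with $d$ priorities in time $n^{O(\log D)}$ \cite{JL17}, where throughout this paper
\[
  D \coloneqq \max(16,\ d/\log n)
\]
and logarithms are binary.
Hausmann and Schr\"oder \cite{HS21} and Arnold, Niwi\'nski and Parys \cite{ANP21} extended them to nested fixed points in finite lattices.
These methods rest on universal trees, for which the exponent $\log D$ cannot be improved \cite{CDF19}, but that lower bound says nothing about other methods.
Indeed, recent work of OpenAI and of Hajiaghayi and Mittal shows that parity games can be solved in polynomial time; see Comin \cite{Comin26} for an account and explicit bounds.
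Those algorithms use rational arithmetic and comparisons, which are not semiring operations.
It is natural to hope that polynomially many semiring operations suffice as well.
We show that they do not, and we determine how many are needed.

\IntroParagraph{Example}
Consider the following system over the tropical semiring, written with the ordinary addition of costs:
\[
  X_1=\min(X_1,\,5+X_2),\qquad X_2=\min(X_2,\,X_3),\qquad X_3=\min(X_3,\,2+X_1).
\]
In the order of the semiring, the least solution is $(\infty,\infty,\infty)$ and the greatest is $(0,0,0)$.
Now give $X_i$ the priority $i$, so that $X_1$ is an innermost least fixed point, $X_2$ a greatest one and $X_3$ an outermost least one.
The solution becomes $(5,0,7)$.
It lists the minimal costs of infinite paths on which the largest recurring priority is even.

\IntroParagraph{Main Result}
Let $\ops_K(n,d)$ be the least number $k$ such that every nested system of size at most $n$ with priorities in $\{1,\dots,d\}$ is solved over $K$ by a circuit with at most $k$ gates.
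The circuit reads the coefficients and uses the operations $+$, $\cdot$ and ${}^\infty$, just as \eqref{eqNaaf} does.

\begin{theorem}\label{thmMain}
Let $K$ be an absorptive, fully-continuous, commutative semiring.
For all sufficiently large $n$ and all $1\le d\le n$,
\[
  \ops_K(n,d) = n^{\Theta(\log D/\log\log D)},
\]
with absolute constants.
In particular, polynomially many operations suffice if, and only if, $d=O(\log n)$, and unrestricted nesting costs $n^{\Theta(\log n/\log\log n)}$.
\end{theorem}

For the Boolean semiring, this determines the monotone circuit complexity of parity games up to a polynomial.
To our knowledge, neither a superpolynomial lower bound nor an upper bound of $n^{o(\log n)}$ was known in that case.

\IntroParagraph{Closed Form}
The link between arbitrary semirings and the Boolean case is a generalization of \eqref{eqNaaf}.
Take any monotone circuit that solves the system over the Booleans, evaluate it on the infinitary powers of the coefficients, and then apply $F^\ell$.
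We prove that this always gives the nested solution.
In the example, the infinitary power turns the costs $5$ and $2$ into $\infty$, the circuit returns $(\infty,0,\infty)$, and $F$ maps this to $(5,0,\infty)$ and then to $(5,0,7)$.

\IntroParagraph{Outline}
Section~\ref{secPrelim} defines nested systems and circuits, and Section~\ref{secClosed} proves the closed form.
The upper and the lower bound of Theorem~\ref{thmMain} are proved in Sections~\ref{secUpper} and~\ref{secLower}, which can be read independently.

\section{Preliminaries}\label{secPrelim}

This section fixes the setting and states the known facts that we use.
We write $[k]=\{1,\dots,k\}$.

\subsection{Semirings}

All semirings $(K,+,\cdot,0,1)$ are commutative, have $0\neq1$ and are \emph{absorptive}, that is, $1+a=1$ for all $a$.
They are ordered by $a\le b \iff a+b=b$.
Then $+$ is the supremum, both operations are monotone, and $ab\le a$.
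We further assume that $K$ is \emph{fully continuous}: the order is a complete lattice, and both operations commute with suprema and infima of nonempty chains.
Examples are the Boolean semiring $\Bool$, the tropical semiring, and the semiring $\Sinf[\bm A]$ of generalized absorptive polynomials.
Every map from the finite set $\bm A$ to $K$ extends to a fully-continuous homomorphism $\Sinf[\bm A]\to K$ \cite{DGNT21}.

The \emph{infinitary power} is $a^\infty=\bigsqcap_{k} a^k$, applied to tuples entry by entry.
It satisfies the following laws \cite[Sect.~5.2 and Appendix~B]{Naaf21}:
\begin{gather}
  (a+b)^\infty=a^\infty+b^\infty,\qquad (ab)^\infty=a^\infty b^\infty, \label{eqHom}\\
  a\,a^\infty=a^\infty a^\infty=(a^\infty)^\infty=a^\infty, \label{eqIdem}\\
  b\le c+ab \;\implies\; b\le c+a^\infty b. \label{eqInd}
\end{gather}
A \emph{term} is an expression built from variables and constants by $+$, $\cdot$ and ${}^\infty$.
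Terms define monotone functions.

\subsection{Nested Equation Systems}

\begin{definition}\upshape
A \emph{nested system} $\EE$ consists of indeterminates $\XX=\{X_1,\dots,X_\ell\}$ with priorities $1\le\Omega(X_1)\le\dots\le\Omega(X_\ell)\le d$ and a finite set of \emph{rules} $\rho=(X,m)$, where $X\in\XX$ and $m$ is a monomial over $\XX$.
Its \emph{size} is $\ell+\sum_{(X,m)}(1+\deg m)$.
A tuple $\tup c$ of coefficients $c_\rho\in K$ determines the equations
\[
  X=P_X, \qquad\text{where } P_X=\sum_{\rho=(X,m)} c_\rho\cdot m,
\]
and the operator $F\colon K^\ell\to K^\ell$ with components $P_X$.
\end{definition}

The \emph{solution} is defined by induction on $\ell$, for arbitrary monotone right-hand sides $P_1,\dots,P_\ell$.
For $\tup y\in K^{\ell-1}$, let $H(\tup y)$ be the least fixed point of $x\mapsto P_1(x,\tup y)$ if $\Omega(X_1)$ is odd, and the greatest one if it is even.
Let $\tup s'$ be the solution of the \emph{reduced system}, which has the right-hand sides $P_i(H(\tup y),\tup y)$ for $i\ge2$.
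The solution is then $\tup s=(H(\tup s'),\tup s')$.
It is a fixed point of $F$, namely the least one if all priorities are odd and the greatest one if all are even.

\subsection{Circuits and Parity Games}

A \emph{circuit} has the coefficients $c_\rho$ and the constants $0,1$ as inputs, binary gates $+$ and $\cdot$, and unary gates ${}^\infty$.
Inputs count as gates.
It \emph{solves $\EE$ over $K$} if its $\ell$ outputs form the solution for every choice of coefficients in $K$.
We count only gates, and not the time needed to construct the circuit.
A circuit without ${}^\infty$ is a \emph{monotone circuit}; over $\Bool$ its gates are $\vee$ and $\wedge$.

Over $\Bool$, we identify $\tup c$ with the set $R=\{\rho \mid c_\rho=1\}$ and consider the following parity game.
At $X$, player Even picks a rule $(X,m)\in R$, and player Odd picks an indeterminate in $m$, from which the play continues.
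A player who cannot move loses.
Even wins an infinite play if the largest priority that occurs infinitely often is even.
We use two classical facts \cite{EJ91,AN01}.
First, the solution has value $1$ at $X$ if Even wins from $X$, and otherwise it has value $0$ and Odd wins from $X$.
Second, each player has one positional strategy that wins from the whole winning region of that player.

\section{Closed Form Solution}\label{secClosed}

In this section we reduce every semiring to the Boolean one.

\begin{theorem}\label{thmClosed}
Let $C$ be a monotone circuit that solves the nested system $\EE$ over $\Bool$.
Then for every $K$ and all coefficients $\tup c$ in $K$, the solution of $\EE$ is
\[
  F^\ell\big(C(\tup c^\infty)\big).
\]
\end{theorem}

We start from the solution of a single equation.
The formula is that of \cite[Sect.~5.2]{Naaf21}, restated without derivatives.

\begin{lemma}\label{lemOne}
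If $P\colon K\to K$ is given by a term, then its least fixed point is $P(0)$ and its greatest fixed point is $P(0)+P(1)^\infty$.
\end{lemma}
\begin{proof}
By \eqref{eqHom} and \eqref{eqIdem}, we can write $P(x)=p_0+\sum_k p_kx^k$ with finitely many exponents $k\in\{1,2,\dots,\infty\}$.
Hence $P(0)\le P(x)\le P(0)+P(1)x$, which gives the first claim.

Let $e=P(1)^\infty=p_0^\infty+\sum_k p_k^\infty$ and $g=P(0)+e$.
By \eqref{eqInd}, $x\le P(x)$ implies $x\le g$.
As $e^k=e$, we have $P(e)\ge p_0+\sum_k p_kp_k^\infty\ge e$, and so $g\le P(g)$.
Then $P(g)\le P(P(g))$, so $P(g)\le g$ as well. \qed
\end{proof}

The next lemma says that the solution is determined by its infinitary power.

\begin{lemma}\label{lemAbove}
Consider a system whose right-hand sides are terms, with operator $F$ and solution $\tup s$.
If $\tup s^\infty\le\tup t\le\tup s$ and $F(\tup t)\le\tup t$, then $\tup t=\tup s$.
\end{lemma}
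\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being trivial.
Write $\tup s=(s_1,\tup s')$ and $\tup t=(t_1,\tup t')$.
We claim that $H(\tup t')\le t_1$.
Clearly $P_1(0,\tup t')\le P_1(\tup t)\le t_1$, which by Lemma~\ref{lemOne} is the claim if $\Omega(X_1)$ is odd.
If it is even, then $P_1(1,\tup t')^\infty\le P_1(1,\tup s')^\infty\le H(\tup s')=s_1$.
Applying ${}^\infty$ gives $P_1(1,\tup t')^\infty\le s_1^\infty\le t_1$, and the claim follows again.

Thus $P_i(H(\tup t'),\tup t')\le P_i(\tup t)\le t_i$ for $i\ge 2$.
The reduced system is given by terms, by Lemma~\ref{lemOne}, so $\tup t'=\tup s'$ by induction.
Finally, $s_1=H(\tup t')\le t_1\le s_1$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmClosed}]
Let $\tup s$ be the solution and $\tup w=\tup s^\infty$.
Repeated use of Lemma~\ref{lemOne} gives a tuple of terms $T$, independent of $K$ and with no constants other than $0$ and $1$, such that $\tup s=T(\tup c)$.
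By \eqref{eqHom}, $\tup w=T(\tup c^\infty)$.
The elements $a^\infty$ form a distributive lattice under $+$ and $\cdot$, on which ${}^\infty$ is the identity.
On this lattice, both $T$ and $C$ are lattice terms.
They agree over $\Bool$, and hence over every bounded distributive lattice.
So $\tup w=C(\tup c^\infty)$.

It remains to show that $\tup s=F^\ell(\tup w)$.
By \eqref{eqHom} and \eqref{eqIdem}, $\tup w=F(\tup s)^\infty=F(\tup w)^\infty\le F(\tup w)$.
The polynomial operator $G(\tup x)=F(\tup w+\tup x)$ therefore satisfies $G^k(\tup 0)=F^k(\tup w)\ge\tup w$ for all $k\ge1$.
By the first formula in \eqref{eqNaaf}, $G^{\ell+1}(\tup 0)=G^\ell(\tup 0)$.
So $\tup t=F^\ell(\tup w)$ is a fixed point of $F$ with $\tup w\le\tup t\le F^\ell(\tup s)=\tup s$, and Lemma~\ref{lemAbove} gives $\tup t=\tup s$. \qed
\end{proof}

If all priorities are even, we may take for $C$ the circuit $F^\ell(\tup 1)$ and recover the second formula in \eqref{eqNaaf}.
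It thus follows algebraically from the first formula and the case of one equation, which answers a question at the end of \cite[Sect.~5]{Naaf21}.

\begin{corollary}\label{corReduction}
For every $K$, we have $\ops_\Bool(n,d)\le\ops_K(n,d)\le\ops_\Bool(n,d)+O(n^2)$.
\end{corollary}
\begin{proof}
The subset $\{0,1\}\subseteq K$ is a copy of $\Bool$, which gives the first inequality.
Over $\Bool$, the gates ${}^\infty$ compute the identity and can be removed.
The second inequality then follows from Theorem~\ref{thmClosed}, as one application of $F$ takes $O(n)$ gates. \qed
\end{proof}

\begin{remark}
Tests on semiring values do not help an algorithm that is to work for all $K$.
If we run it over $\Sinf[\bm A]$, with distinct indeterminates as coefficients, the operations it executes form a circuit.
Applying homomorphisms shows that this circuit solves the system over every $K$, so the lower bound of Theorem~\ref{thmMain} applies to it.
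Tests can help in a particular semiring.
In the tropical semiring, $\tup c^\infty$ is a Boolean tuple, so by Theorem~\ref{thmClosed} it suffices to solve one parity game, by any algorithm, and to apply $F^\ell$.
\end{remark}

\section{The Upper Bound}\label{secUpper}

By Corollary~\ref{corReduction}, the upper bound of Theorem~\ref{thmMain} amounts to the following.

\begin{theorem}\label{thmUpper}
Let $n\ge16$ and $d\le n$.
Every nested system of size at most $n$ with priorities in $[d]$ is solved over $\Bool$ by a monotone circuit with $n^{O(\log D/\log\log D)}$ gates.
\end{theorem}

A universal tree encodes the progress measure of one player, and pays a factor of about $D$ each time the number of relevant indeterminates is halved.
We use the measures of both players, as the symmetric algorithm of \cite{JMOT20} also does.
For a factor of $D^{O(1)}$, this lets us divide that number by a power of $\log D$.

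\subsection{Protocols and Measures}

We describe the circuit by a communication protocol between Alice and Bob, who hold sets of rules $R$ and $R'$.
The translation is Razborov's dag-like version \cite{Raz95,Sok17} of the Karchmer--Wigderson game \cite{KW90}.

\begin{lemma}\label{lemKW}
Let $\Pi$ be a finite partially ordered set of states, each with two families $\cA_\pi,\cB_\pi$ of sets of rules.
Suppose that for each $\pi$ there is a deterministic protocol with at most $k$ bits of communication that, given $(R,R')\in\cA_\pi\times\cB_\pi$, outputs a rule in $R\setminus R'$ or a state $\pi'<\pi$ with $(R,R')\in\cA_{\pi'}\times\cB_{\pi'}$.
Then there is a monotone circuit with $O(2^k|\Pi|)$ gates that has, for each $\pi$, a gate with value $1$ on $\cA_\pi$ and $0$ on $\cB_\pi$.
\end{lemma}
\begin{proof}
Treat the states in increasing order.
For each node of the protocol tree of $\pi$, consider the inputs in $\cA_\pi$ that agree with Alice's messages so far and the inputs in $\cB_\pi$ that agree with Bob's.
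We build a gate with value $1$ on the former and $0$ on the latter.
At a leaf, take a constant if one of the two families is empty, and otherwise the input $c_\rho$ or the gate of $\pi'$ named by the leaf.
At an inner node, take $\vee$ if Alice speaks and $\wedge$ if Bob speaks. \qed
\end{proof}

For each $R$, fix a positional winning strategy of Even on her winning region $W$.
It defines a graph on $W$ in which the largest priority on every cycle is even.
We use the usual progress measure $\mu\colon W\to\Nat^d$ \cite{Jur00}.
For odd $p$, let $\mu(X)_p$ be the largest number of occurrences of $p$ on a path from $X$ without larger priorities.
It is finite, and it is $0$ if $\Omega(X)>p$.
For even $p$, let $\mu(X)_p=0$.
Along an edge $X\to Y$, no entry with index at least $\Omega(X)$ increases, and the entry with index $\Omega(X)$ decreases if $\Omega(X)$ is odd.

Dually, for each $R'$ fix a positional winning strategy of Odd on his winning region $W'$, and define $\nu\colon W'\to\Nat^d$ by counting even priorities.
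We order tuples lexicographically, the highest index being the most significant.
If $X\to Y$ is an edge of both strategy graphs, then
\begin{equation}\label{eqDescent}
  \mu(Y)+\nu(Y)<\mu(X)+\nu(X).
\end{equation}
The players will follow such edges.
The difficulty is to witness the descent \eqref{eqDescent} with few states.

\subsection{Locating a Tuple among Pivots}

Fix $B\ge2$ and an even $e\ge 2$.
For $u,u'\in\Nat^e$, let $\Delta(u,u')=0$ if $u=u'$.
Otherwise let $\Delta(u,u')=\pm p$, where $p$ is the highest index at which they differ and the sign is that of $u_p-u'_p$.
In this subsection, Alice's tuples $u$ vanish at even indices and Bob's tuples $v$ vanish at odd indices.
The following properties are immediate.
\begin{enumerate}
\item[(a)] $\Delta$ is monotone in its first argument, and $|\Delta|$ is an ultrametric.
\item[(b)] $\Delta(u,u')$ is odd or zero, and $\Delta(v,v')$ is even. So their absolute values differ unless both are zero, and $\Delta(u+v,u'+v')$ is the one with the larger absolute value.
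\end{enumerate}

Let Alice hold \emph{pivots} $u_1,\dots,u_B$ and Bob hold pivots $v_1,\dots,v_B$, and put $\gamma_{ii'}=|\Delta(u_i,u_{i'})|$ and $\delta_{jj'}=|\Delta(v_j,v_{j'})|$.
As in fusion trees \cite{FW93}, we locate a tuple $u+v$ by its nearest pivots.
To infer its position among the tuples $u_i+v_j$, we need to know how the numbers $\gamma_{ii'}$ compare with the numbers $\delta_{jj'}$.
Storing all these numbers would be too expensive.
We store only a guess for each comparison, and two sums that measure how good the guesses are.

\begin{definition}\upshape
A \emph{record} consists of
\begin{itemize}
\item a \emph{level} $x\in\{0,\dots,e\}$ and indices $i_0,j_0\in[B]$,
\item vectors $s,t\in\{-1,0,1\}^B$, at least one of which has no zero entry if $x>0$,
\item \emph{guesses} $\varepsilon_{ii'jj'}\in\{-1,1\}$ for all $i,i',j,j'\in[B]$,
\item integers $S,S',T,T'$ of absolute value at most $B^4e$.
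\end{itemize}
Its \emph{key} is the pair $(S'-S,\ T+T')$.
Keys are compared by their first component and then by their second.
\end{definition}

Given a record, put $\alpha_i=s_i\max(x,\gamma_{i_0i})$ and $\beta_j=t_j\max(x,\delta_{j_0j})$.
Let $G$ be the set of pairs $(i,j)\in[B]^2$ such that $t_j=0$, or $s_i\neq0$ and $\varepsilon_{i_0ij_0j}=1$.
The record is \emph{valid} for Alice if the first of the following lines holds, and for Bob if the second does:
\begin{align*}
  S&=\sum_{i,i',j,j'}\varepsilon_{ii'jj'}\,\gamma_{ii'}, & T&=\sum_{(i,j)\in G}\alpha_i,\\
  S'&=\sum_{i,i',j,j'}\varepsilon_{ii'jj'}\,\delta_{jj'}, & T'&=\sum_{(i,j)\notin G}\beta_j.
\end{align*}
It is \emph{honest} if $\varepsilon_{ii'jj'}(\gamma_{ii'}-\delta_{jj'})\ge0$ for all indices.
Let $\langle k\rangle_x=k$ if $|k|\ge x$, and $\langle k\rangle_x=0$ otherwise.
We say that $u$ \emph{matches} the record if $\langle\Delta(u,u_i)\rangle_x=\alpha_i$ for all $i$, and that $v$ matches it if $\langle\Delta(v,v_j)\rangle_x=\beta_j$ for all $j$.
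Validity and matching can be checked by each player alone, whereas honesty cannot.

\begin{lemma}\label{lemRecordExists}
For all $u,v$ there is an honest record that is valid for both players and is matched by $u$ and $v$.
The players can find it with $O(B^2\log e)$ bits of communication.
\end{lemma}
\begin{proof}
The players announce all numbers $\gamma_{ii'}$, $\delta_{jj'}$, $\Delta(u,u_i)$ and $\Delta(v,v_j)$.
Choose $i_0$ and $j_0$ to minimize $|\Delta(u,u_{i_0})|$ and $|\Delta(v,v_{j_0})|$, and let $x$ be the larger of the two minima.
Let $s_i$ and $t_j$ be the signs of $\langle\Delta(u,u_i)\rangle_x$ and $\langle\Delta(v,v_j)\rangle_x$.
If $x>0$, the player whose minimum is $x$ has no zero sign.
As $|\Delta(u,u_{i_0})|\le x$, the ultrametric inequality gives $\max(x,|\Delta(u,u_i)|)=\max(x,\gamma_{i_0i})$.
So $u$ matches, and likewise $v$.
Choose honest guesses, and define $S,S',T,T'$ by the equations for validity. \qed
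\end{proof}

\begin{lemma}[progress]\label{lemProgress}
Let $\kappa$ be a record that is valid for both players and is matched by $u$ and $v$.
Suppose that $u'+v'\le u+v$ and that $u'$ or $v'$ does not match $\kappa$.
Then the record $\kappa'$ that Lemma~\ref{lemRecordExists} gives for $u',v'$ has a smaller key than $\kappa$.
\end{lemma}
\begin{proof}
Every record that is valid for both players has
\[
  S'-S=-\sum\varepsilon_{ii'jj'}(\gamma_{ii'}-\delta_{jj'})\ \ge\ -\sum|\gamma_{ii'}-\delta_{jj'}|,
\]
with equality exactly if it is honest.
So we are done if $\kappa$ is not honest.
Otherwise the keys have the same first component, and we compare the second.

Let $M_{ij}=\Delta(u+v,u_i+v_j)$.
We claim that $T+T'=\sum_{i,j}M_{ij}$.
The condition on $s$ and $t$ implies $|M_{ij}|\ge x$.
By (b), $M_{ij}$ is therefore the one of $\alpha_i,\beta_j$ with the larger absolute value, and a tie occurs only if both are zero.
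By honesty and the definition of $G$, we have $|\alpha_i|\ge|\beta_j|$ for $(i,j)\in G$, and $|\alpha_i|\le|\beta_j|$ for $(i,j)\notin G$.
This proves the claim.
In the same way, the second component of the key of $\kappa'$ is $\sum_{i,j}M'_{ij}$, where $M'_{ij}=\Delta(u'+v',u_i+v_j)$.

By (a), $M'_{ij}\le M_{ij}$ for all $i,j$, so it remains to exclude $M'=M$.
Let $x,i_0,j_0$ be those of $\kappa$.
As $|\alpha_{i_0}|,|\beta_{j_0}|\le x$, we have $|M_{i_0j_0}|\le x$.
If $M'=M$, then both $|\Delta(v,v_{j_0})|$ and $|\Delta(v',v_{j_0})|$ are at most $x$.
By (b), $\langle\Delta(u,u_i)\rangle_x$ and $\langle\Delta(u',u_i)\rangle_x$ are then both equal to $\langle M_{ij_0}\rangle_x$ if $M_{ij_0}$ is odd, and both equal to $0$ otherwise.
So $u'$ matches $\kappa$.
By symmetry $v'$ matches $\kappa$ as well, contrary to the assumption. \qed
\end{proof}

\subsection{Proof of the Upper Bound}

\begin{proof}[of Theorem~\ref{thmUpper}]
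Let $B=\lceil(\log D)^{1/4}\rceil$, $r=\lceil\log_B n\rceil$ and $e=2\lceil d/(2r)\rceil$.
Pad the tuples $\mu(X)$ and $\nu(X)$ with zeros at the indices $d+1,\dots,re$, and cut them into $r$ \emph{blocks} of length $e$, numbered from the most significant one.

\smallskip\noindent\emph{States.}
A state is a sequence $\pi=(X,\kappa_1,\dots,\kappa_k)$ of an indeterminate and $k\le3r$ records in which no record comes after the $r$th record of level $0$.
It is \emph{complete} if it has $r$ records of level $0$.
The \emph{block of step $h$} is the block with number $b+1$, where $b$ is the number of records of level $0$ before $\kappa_h$.

Given $R$, Alice defines sets $W=I_1\supseteq I_2\supseteq\cdots$ as follows.
Her tuple for $Y$ at step $h$ is the part of $\mu(Y)$ in the block of step $h$.
She sorts the members of $I_h$ by their tuples, and takes the tuple at position $\lceil i|I_h|/B\rceil$ as the pivot $u_i$ of step $h$.
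The set $I_{h+1}$ consists of the members of $I_h$ whose tuple matches $\kappa_h$.
We put $R\in\cA_\pi$ if $X$ belongs to each of $I_1,\dots,I_{k+1}$ and each $\kappa_h$ is valid for Alice with the pivots of step $h$.
Bob defines sets $W'=J_1\supseteq J_2\supseteq\cdots$ from $\nu$ in the same way, and this defines $\cB_\pi$.

If $\kappa_h$ has level $0$, then all members of $I_{h+1}$ have the tuple $u_{i_0}$.
By induction, $\mu$ is thus constant on $I_h$ in all blocks before that of step $h$, and so is $\nu$ on $J_h$.
If $\kappa_h$ has positive level and $s$ has no zero entry, then the tuples of $I_{h+1}$ differ from all pivots and lie on the same side of each, so $|I_{h+1}|\le|I_h|/B$.
Likewise, $|J_{h+1}|\le|J_h|/B$ if $t$ has no zero entry.
As long as both sets are nonempty, there are hence at most $2r$ records of positive level.
So the sequences produced below automatically respect the bound $k\le 3r$.

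We put $\pi'<\pi$ if the sequence of keys of $\pi'$ properly extends that of $\pi$, or is smaller at the first place where the two differ.

\smallskip\noindent\emph{Protocols.}
Let $(R,R')\in\cA_\pi\times\cB_\pi$.
If $\pi$ is not complete, the players append the record that Lemma~\ref{lemRecordExists} gives for their tuples for $X$ at step $k+1$.
The result is a smaller state.

If $\pi$ is complete, Alice announces the rule $\rho\in R$ that her strategy picks at $X$.
If $\rho\notin R'$, Bob says so, and the output is $\rho$.
Otherwise he announces the indeterminate $Y$ that his strategy picks, so that $Y\in W\cap W'$ and \eqref{eqDescent} holds.
As $\pi$ is complete, $\mu+\nu$ is constant on $I_{k+1}\cap J_{k+1}$, so $Y$ is not in this set.
With $O(\log n)$ bits, the players find the least $h$ with $Y\notin I_{h+1}\cap J_{h+1}$.
Let $u,v$ be their tuples for $X$ at step $h$, and $u',v'$ those for $Y$.
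Both $X$ and $Y$ lie in $I_h\cap J_h$, so their measures agree in all earlier blocks, and \eqref{eqDescent} gives $u'+v'\le u+v$.
The players compute the record $\kappa'$ for $u',v'$ and output $\pi'=(Y,\kappa_1,\dots,\kappa_{h-1},\kappa')$.
Then $(R,R')\in\cA_{\pi'}\times\cB_{\pi'}$, and $\pi'<\pi$ by Lemma~\ref{lemProgress}.

Now apply Lemma~\ref{lemKW}.
The gate of the state $(X)$ has value $1$ whenever Even wins from $X$ and value $0$ whenever Odd does, so the circuit solves the system.

\smallskip\noindent\emph{Size.}
We have $B^4\le16\log D$ and $e\le D\log B+2\le D^2$.
The number of records is thus at most
$(e+1)\,B^2\,9^B\,2^{B^4}(2B^4e+1)^4=D^{O(1)}$.
As $r=O(\log n/\log\log D)$, the number of states is $n\cdot D^{O(r)}=n^{O(\log D/\log\log D)}$.
Each protocol uses $O(\log n+B^2\log D)$ bits.
Since $D\le n$, this contributes a factor of $n^{O(\sqrt{\log D})}$, which is within the same bound. \qed
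\end{proof}

\section{The Lower Bound}\label{secLower}

This section shows that Theorem~\ref{thmUpper} is optimal.
Throughout, $B$ is a sufficiently large integer and $r$ is an integer with $(B+1)^r\ge2^B$.
We put
\[
  N=(B+1)^r,\qquad M=2^B,\qquad w=\Big\lfloor\frac{B}{40\log(B+1)}\Big\rfloor,\qquad C=3w+1.
\]
Note that $M\le N$, $C\le B\le\log N$, $1\le w\le r/40$ and $N^w\le2^{Br/40}$.

\begin{theorem}\label{thmLower}
There is a nested system of size at most $N^9$, with priorities at most $2M(Br+1)$, such that every monotone circuit solving it over $\Bool$ has more than $N^w$ gates.
\end{theorem}

The system describes a recursive program that compares numbers taken from two hidden tables.
The program terminates for every pair of tables, and a small circuit has to verify this by following it step by step.
However, a gate of a small circuit says so little about the tables that we can always change them and send the program round another loop.
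This will produce an infinite descending sequence of gates.

\subsection{The Hard System}

A \emph{node} is a word over $\{0,\dots,B\}$ of length at most $r$.
The $N$ words of length $r$ are \emph{leaves}, and the others are \emph{inner nodes}.
A \emph{table} $a$ assigns a vector $a_u\in[M]^B$ to each inner node $u$.
For tables $a,b$, the procedure for a leaf does nothing, and the procedure for an inner node $u$ is the following.
\begin{enumerate}
\item Call the procedure for $u0$.
\item For $i=1,\dots,B$: if $a_{u,i}\le b_{u,i}$, call the procedure for $ui$, compare again, and go back to line~1 if now $a_{u,i}>b_{u,i}$.
\end{enumerate}

Formally, the \emph{locations} of the program are $\Start$, $\In(u)$ and $\Out(u)$ for all nodes $u$, and $\Test(u,i)$ for inner nodes $u$ and $i\in[B]$.
There are at most $6N$ of them.
We write $\Stop=\Out(\epsilon)$, where $\epsilon$ is the empty word, and $\Test(u,B+1)=\Out(u)$.
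Each location $v\neq\Stop$ has successors $v_0$ and $v_1$, one for each \emph{outcome} $\sigma\in\{0,1\}$.
For leaves $\lambda$, inner nodes $u$ and $i\in[B]$, they are as follows:
\[
\begin{array}{c|cccc|cc}
 v & \ \Start\ & \ \In(\lambda)\ & \ \In(u)\ & \ \Out(u0)\ & \ \Test(u,i)\ & \ \Out(ui)\\ \hline
 v_0\ & \In(\epsilon) & \Out(\lambda) & \In(u0) & \Test(u,1)\ & \In(ui) & \ \Test(u,i+1)\\
 v_1\ & \In(\epsilon) & \Out(\lambda) & \In(u0) & \Test(u,1)\ & \ \Test(u,i+1) & \In(u0)
\end{array}
\]
For $v\in\{\Test(u,i),\Out(ui)\}$, let $a(v)=a_{u,i}$, and let the \emph{rank} of $v$ be $B(r-1-|u|)+i$.
All other locations have $a(v)=1$ and rank $0$.
Given tables $a,b$, let $\nxt(v)=v_1$ if $a(v)>b(v)$, and $\nxt(v)=v_0$ otherwise.
We say that $v$ \emph{reaches} $v'$ if $v'=\nxt^k(v)$ for some $k\ge0$.

Let $L(u)$ consist of the locations $\In(u')$, $\Out(u')$ and $\Test(u',i)$ for all nodes $u'$ that have $u$ as a prefix.
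This set can be entered only at $\In(u)$ and left only from $\Out(u)$.

\begin{lemma}\label{lemProgram}
\begin{enumerate}
\item For all tables $a,b$, every location in $L(u)$ reaches $\Out(u)$.
If $u$ is an inner node, then $\Out(u0)$ reaches every $\Test(u,i)$.
\item Whether a location outside $L(u)$ reaches $\In(u)$ depends only on the entries of $a$ and $b$ at proper prefixes of $u$.
\item For every infinite path of locations, with arbitrary outcomes, there are $u$ and $i\in[B]$ such that, among the locations visited infinitely often, those of maximal rank are exactly $\Test(u,i)$ and $\Out(ui)$.
From some point on, the first is always left with outcome $0$ and the second with outcome $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use induction from the leaves.
The locations $\Test(u,i)$ and $\Out(ui)$ have the same outcome, so $\Test(u,i)$ reaches $\Test(u,i+1)$ in either case.
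A location in $L(ui)$ reaches $\Out(ui)$, and then $\Test(u,i+1)$ or $\In(u0)$.
The claims follow.

For (2), consider a child $u'$ of a proper prefix of $u$ that is not itself a prefix of $u$.
By (1), every location in $L(u')$ reaches $\Out(u')$, whatever the tables are.
The step from $\Out(u')$ only uses entries at proper prefixes of $u$, and so do the steps from all locations outside $L(u)$ and these sets $L(u')$.

For (3), let $u$ be a longest node such that the path eventually stays in $L(u)$.
Then $u$ is an inner node, and $\Out(u)$ is visited only finitely often.
The path does not stay in the set of any child of $u$, so it returns to $\In(u0)$ infinitely often.
Let $i$ be maximal such that $\Test(u,i)$ is visited infinitely often.
As $\Test(u,i+1)$ is eventually avoided, the path then always enters $L(ui)$ with outcome $0$ and leaves it with outcome $1$.
For $i'>i$, the set $L(ui')$ is entered only finitely often.
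All remaining locations of $L(u)$ have smaller rank. \qed
\end{proof}

To force a circuit to follow the program, we replace each location by many copies.
A \emph{cell} is a pair $(v,j)$ of a location and a \emph{column} $j\in[C]$.
Each cell contains $N^2$ \emph{slots}, so there are at most $N^4$ slots in total.
The \emph{initial cell} is $(\Start,1)$.
The system has the following equations, where $s$ is a slot at location $v$, $t\in[M]$, $\sigma\in\{0,1\}$ and $j\in[C]$:
\begin{align*}
  Y&=\sum_{s\text{ in the initial cell}} c_s\,X_s,\\
  X_s&=c_s &&\text{if } v=\Stop,\\
  X_s&=\sum_{t}\ \prod_{\sigma,j} Z_{s,t,\sigma,j} &&\text{if } v\neq\Stop,\\
  Z_{s,t,\sigma,j}&=\sum_{s'\text{ in the cell }(v_\sigma,j)} c_{s,t,\sigma,s'}\,X_{s'} &&\text{if } v\neq\Stop.
\end{align*}
The coefficients in the third line are always set to $1$.
If $v$ has rank $k$, then $Z_{s,t,\sigma,j}$ has priority $2Mk+2t-\sigma$.
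All other indeterminates have priority $1$.
There are at most $2MCN^4\le N^6$ equations of the last kind, so the size and the priorities are within the bounds of Theorem~\ref{thmLower}.

A \emph{selection} is a set $x$ of slots with exactly one slot from each cell.
A \emph{labeling} is a map $y$ from the slots to $\{0,\dots,C\}$.
We use two families of Boolean coefficients.
\begin{itemize}
\item The \emph{positive input} $(a,x)$ has $c_s=1$ iff $s\in x$. It has $c_{s,t,\sigma,s'}=1$ iff $s,s'\in x$ and $t=a(v)$.
\item The \emph{negative input} $(b,y)$ has $c_s=0$ iff either $s$ is in the initial cell and $y(s)=0$, or $s$ is at $\Stop$ and $y(s)\neq0$.
It has $c_{s,t,\sigma,s'}=0$ iff $\sigma$ is the truth value of $t>b(v)$, $y(s)$ is the column of $s'$, and $y(s')=0$.
\end{itemize}

\begin{lemma}\label{lemInputs}
The solution has $Y=1$ on all positive inputs and $Y=0$ on all negative inputs.
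\end{lemma}
\begin{proof}
On $(a,x)$, Even always picks $t=a(v)$ and the slot in $x$.
She can always move.
In an infinite play, take $u,i$ from Lemma~\ref{lemProgram}(3), and let $k$ be the rank of $\Test(u,i)$.
The largest recurring priority is $2Mk+2a_{u,i}$, which is even.

On $(b,y)$, Odd answers the choice of $t$ at $X_s$ with $j=y(s)$ and with the truth value $\sigma$ of $t>b(v)$.
Then Even can only ever move to slots with a nonzero label, so this answer is always possible, and she has no move at $\Stop$.
In an infinite play, take $u,i,k$ as before.
Outcome $0$ means $t\le b_{u,i}$ and gives a priority of at most $2Mk+2b_{u,i}$.
Outcome $1$ means $t>b_{u,i}$ and gives a larger, odd priority.
So Odd wins. \qed
\end{proof}

\subsection{Small Circuits Follow the Program}

Assume from now on, for a contradiction, that a monotone circuit with at most $N^w$ gates computes $Y$.
We order its gates so that each comes after its arguments.
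This subsection is an elementary form of lifting with the index gadget \cite{RM99,GGKS18,LMMPZ22}.
We need to redo the argument because it must treat the tables $a$ and $b$ separately.
The removal of small exceptional sets gate by gate, here and in the next subsection, follows \cite{GGKS18}.
\emph{Density} always refers to the uniform distribution on all selections, labelings or tables.

Let $U$ be a set of selections.
A set $\alpha$ of at most $w$ slots is a \emph{core} of $U$ if, for every set $\Phi$ of at most $N$ slots that is disjoint from $\alpha$, some $x\in U$ contains $\alpha$ and is disjoint from $\Phi$.
Let $U^*$ consist of the members of $U$ that contain a core of $U$.

Let $V$ be a set of labelings.
A labeling $\zeta$ of at most $w$ slots is \emph{frequent} in $V$ if its extensions in $V$ have density at least $N^{-10w}$.
Let $V^*$ consist of the members of $V$ whose restrictions to at most $w$ slots are all frequent in $V$.

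\begin{lemma}\label{lemClean}
The sets $U\setminus U^*$ and $V\setminus V^*$ have density at most $N^{-w-1}$.
\end{lemma}
\begin{proof}
For each set $\alpha$ of at most $w$ slots that is not a core, fix a set $\Phi(\alpha)$ that witnesses this.
Let $x\in U\setminus U^*$.
Starting from $\alpha=\emptyset$, we can add a slot of $x\cap\Phi(\alpha)$ to $\alpha$, and do so $w+1$ times.
So $x$ contains one of at most $N^{w+1}$ fixed sets of $w+1$ slots, and each of them lies in a fraction of at most $N^{-2(w+1)}$ of all selections.
For $V$, there are at most $N^{8w}$ labelings of at most $w$ slots, and each one that is not frequent removes a set of density less than $N^{-10w}$. \qed
\end{proof}

For each gate $g$ we define a set $U_g(a)$ of selections and a set $V_g(b)$ of labelings, omitting $a$ and $b$ when they are clear.
If $g$ is an input or a constant, then $U_g$ consists of the $x$ such that $g$ is $1$ on $(a,x)$, and $V_g$ of the $y$ such that $g$ is $0$ on $(b,y)$.
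Otherwise,
\begin{align*}
  U_g&=U_{g_1}^*\cup U_{g_2}^*, & V_g&=V_{g_1}^*\cap V_{g_2}^* &&\text{if } g=g_1\vee g_2,\\
  U_g&=U_{g_1}^*\cap U_{g_2}^*, & V_g&=V_{g_1}^*\cup V_{g_2}^* &&\text{if } g=g_1\wedge g_2.
\end{align*}

\begin{definition}\upshape
A \emph{position} $\pi$ consists of a gate $g$, a labeling $\zeta$ of a set $\alpha$ of at most $w$ slots, and prescribed values of $a(v)$ and $b(v)$ for the locations $v$ of these slots.
A table $a$ \emph{fits} $\pi$ if it has the prescribed values $a(v)$ and $\alpha$ is a core of $U_g(a)$.
A table $b$ fits $\pi$ if it has the prescribed values $b(v)$ and $\zeta$ is frequent in $V_g(b)$.
\end{definition}

There are at most $N^w\big(N^4(C+1)M^2+1\big)^w\le N^{9w}$ positions.
The \emph{output position} consists of the gate $g$ that computes $Y$ and the empty labeling.
All tables fit it.
Indeed, by Lemma~\ref{lemInputs} and induction on the gates, $U_g$ contains every selection that lies in none of the sets $U_h\setminus U_h^*$, and similarly for $V_g$.
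By Lemma~\ref{lemClean}, both sets thus have density at least $1-1/N$, while the selections that meet a given set of $N$ slots have density at most $1/N$.

For a partial labeling $\zeta$, let $\act(\zeta)$ consist of $\Start$ and the locations of the slots with a nonzero label.
We call these locations \emph{active}.
Given $a,b$, a cell is \emph{demanded} by $\zeta$ if it is the initial cell or has the form $(\nxt(v),\zeta(s))$ for a slot $s$ at a location $v\neq\Stop$ with $\zeta(s)\neq0$.
We call $\zeta$ \emph{consistent} if it gives the label $0$ to no slot in a demanded cell.
For the labeling of a position, this property is the same for all fitting tables, because the position prescribes the relevant values.

\begin{lemma}[step]\label{lemStep}
Let $a,b$ fit a position with gate $g$ and consistent labeling $\zeta$.
Suppose that neither an active location nor its successor under $\nxt$ is $\Stop$.
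Then $a,b$ fit a position with an earlier gate and a consistent labeling $\zeta'$ such that
$\act(\zeta')\subseteq\act(\zeta)\cup\nxt(\act(\zeta))$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the domain of $\zeta$, and let $V$ be the set of extensions of $\zeta$ in $V_g$.
Take a maximal family of pairwise disjoint sets of at most $2w$ slots such that each set has a labeling with no extension in $V$.
If the family has $k$ members, then $N^{-10w}\le(1-(C+1)^{-2w})^k$.
As $(C+1)^{2w}\le2^{B/20}\le N^{1/20}$, the union $\Phi$ of the family has at most $2w\cdot N^{1/20}\cdot10w\ln N\le N$ slots.
Since $\alpha$ is a core, some $x\in U_g$ contains $\alpha$ and is disjoint from $\Phi\setminus\alpha$.

Let $\beta\subseteq x$ have at most $2w$ slots, and choose a column $j$ that contains no slot of $\alpha\cup\beta$.
Extend $\zeta$ to a labeling $\zeta_\beta$ of $\alpha\cup\beta$ by giving a new slot the label $j$ if its cell is demanded by $\zeta$, and the label $0$ otherwise.
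All newly demanded cells lie in column $j$, so $\zeta_\beta$ is consistent.
Moreover, $\act(\zeta_\beta)\subseteq\act(\zeta)\cup\nxt(\act(\zeta))$.
Both properties pass to restrictions of $\zeta_\beta$.
As $\beta\setminus\alpha$ is disjoint from $\Phi$ and the family is maximal, some $y_\beta\in V_g$ extends $\zeta_\beta$.

If $g=g_1\vee g_2$, then $x\in U_{g_i}^*$ for some $i$, so $x$ contains a core $\beta$ of $U_{g_i}$.
As $y_\beta\in V_{g_i}^*$, the restriction of $\zeta_\beta$ to $\beta$ is frequent in $V_{g_i}$.
If $g=g_1\wedge g_2$, then $x$ contains cores $\beta_1$ of $U_{g_1}$ and $\beta_2$ of $U_{g_2}$, and we put $\beta=\beta_1\cup\beta_2$.
We have $y_\beta\in V_{g_i}^*$ for some $i$, so the restriction of $\zeta_\beta$ to $\beta_i$ is frequent in $V_{g_i}$.
In both cases, the required position consists of $g_i$, this restriction, and the actual values of $a$ and $b$.

The gate $g$ is not a constant, as $U_g$ and $V_g$ are nonempty.
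Suppose that it is a coefficient.
It has value $1$ on $(a,x)$, so the slots in its index form a set $\beta\subseteq x$, and $t=a(v)$ if it is $c_{s,t,\sigma,s'}$.
It has value $0$ on $(b,y_\beta)$.
By the definition of negative inputs, $\zeta_\beta$ is then inconsistent or makes $\Stop$ active, and both are impossible. \qed
\end{proof}

\subsection{Proof of the Lower Bound}

We now show that the tables can almost always be changed.
Let $\cA$ be a set of tables, $a$ a table and $u$ an inner node.
Put
\[
  \cA[u,a]=\{a'_u \mid a'\in\cA \text{ agrees with } a \text{ at all proper prefixes of } u\}\subseteq[M]^B.
\]
Let $\lambda$ be a leaf with prefix $ui$, where $0\le i\le B$.
We say that $a$ is \emph{stuck} at $u$, with respect to $\cA$ and $\lambda$, if $a_u\in\cA[u,a]$ and
\begin{itemize}
\item $i=0$ and $|\cA[u,a]|\le(M/2)^B$, or
\item $i\ge1$ and no vector in $\cA[u,a]$ has an $i$th entry larger than $a_{u,i}$.
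\end{itemize}
Let $\Bad(\cA)$ be the set of all $a\in\cA$ that, for some leaf $\lambda$, are stuck at $r/3$ or more of its $r$ proper prefixes.

\begin{lemma}\label{lemBad}
For every $\cA$, the set $\Bad(\cA)$ has density less than $N^{-9w}$.
\end{lemma}
\begin{proof}
Fix $\lambda$, and reveal a random table along the prefixes of $\lambda$, starting at the root.
When we come to $u$, the set $\cA[u,a]$ is already determined.
So the conditional probability of being stuck at $u$ is at most $2^{-B}$ in the first case, and at most $1/M=2^{-B}$ in the second.
A union bound over the leaves and the sets of prefixes bounds the density by $N\,2^r\,2^{-Br/3}\le N^{2w}\,2^{-Br/3}$.
This is less than $N^{-9w}$, as $N^{11w}\le2^{11Br/40}$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmLower}]
Order the positions linearly, compatibly with the order of their gates.
Inductively, let $\cA_\pi$ be the set of tables $a$ that fit $\pi$ and do not lie in $\Bad(\cA_{\pi'})$ for any earlier $\pi'$.
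Define $\cB_\pi$ in the same way for the tables $b$.
For a position $\pi$ with labeling $\zeta$, tables $a,b$ and a leaf $\lambda$, call $(\pi,a,b,\lambda)$ \emph{good} if
\begin{enumerate}
\item[(i)] $a\in\cA_\pi\setminus\Bad(\cA_\pi)$, $b\in\cB_\pi\setminus\Bad(\cB_\pi)$, and $\zeta$ is consistent,
\item[(ii)] $a_{u,i}=b_{u,i}$ for every prefix $ui$ of $\lambda$ with $i\ge1$,
\item[(iii)] every active location reaches $\In(\lambda)$.
\end{enumerate}
There are at most $N^{9w}$ positions, so by Lemma~\ref{lemBad} some $a$ avoids all sets $\Bad(\cA_\pi)$, and some $b$ avoids all sets $\Bad(\cB_\pi)$.
Together with the output position and $\lambda=0^r$, they form a good tuple.
We show that every good tuple $(\pi,a,b,\lambda)$ yields a good tuple with an earlier gate, which is absurd.

\smallskip\noindent\emph{Choosing a node.}
As $ui$ ranges over the $r$ nonempty prefixes of $\lambda$, the sets $L(u)\setminus L(ui)$ are pairwise disjoint and do not contain $\Start$.
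So at most $w\le r/3$ of them contain an active location.
By (i), each of $a$ and $b$ is stuck at fewer than $r/3$ of the nodes $u$.
We can thus fix a prefix $ui$ of $\lambda$ such that neither $a$ nor $b$ is stuck at $u$, and $L(u)\setminus L(ui)$ contains no active location.

\smallskip\noindent\emph{Changing the tables.}
We choose $a'\in\cA_\pi$ and $b'\in\cB_\pi$ that agree with $a$ and $b$ at all proper prefixes of $u$, and a new leaf $\lambda'$.

Suppose first that $i=0$.
Then $\cA_\pi[u,a]$ and $\cB_\pi[u,b]$ both have more than $(M/2)^B$ members.
If their projections to each of the $B$ coordinates were disjoint, the product of their sizes would be at most $(M/2)^{2B}$.
So we can choose $a',b'$ with $a'_{u,k}=b'_{u,k}$ for some $k\in[B]$.
We put $\lambda'=uk0\cdots0$.

Suppose now that $i\ge1$.
As $a$ is not stuck at $u$, we can choose $a'$ with $a'_{u,i}>a_{u,i}=b_{u,i}$.
We put $b'=b$ and $\lambda'=u0\cdots0$.

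In both cases, (ii) holds for $a',b',\lambda'$, and $\zeta$ remains consistent.
Moreover, both $\In(u)$ and $\Out(ui)$ reach $\In(\lambda')$ under $a',b'$.
In the first case, they reach $\Test(u,k)$ by Lemma~\ref{lemProgram}(1), and the outcome there is $0$.
In the second case, both lead directly to $\In(u0)$.

\smallskip\noindent\emph{Taking a step.}
An active location outside $L(u)$ reaches $\In(u)$ under $a,b$ by (iii), and hence also under $a',b'$ by Lemma~\ref{lemProgram}(2).
Every other active location lies in $L(ui)$ and so reaches $\Out(ui)$.
Thus all active locations reach $\In(\lambda')$ under $a',b'$.
The location $\In(\lambda')$ lies in $L(u)\setminus L(ui)$ and is therefore not active, so their successors under $\nxt$ reach it as well.
In particular, none of these locations is $\Stop$.

Lemma~\ref{lemStep}, applied to $a',b'$, now gives a position $\pi'$ with an earlier gate that is fitted by $a',b'$ and whose labeling is consistent and satisfies (iii) for $\lambda'$.
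Since $a'\in\cA_\pi$, the table $a'$ avoids the bad sets of all positions before $\pi$, including that of $\pi'$.
So $a'\in\cA_{\pi'}\setminus\Bad(\cA_{\pi'})$, and likewise for $b'$.
Hence $(\pi',a',b',\lambda')$ is good. \qed
\end{proof}

It remains to choose the parameters.

\begin{proof}[of Theorem~\ref{thmMain}]
By Corollary~\ref{corReduction}, it suffices to consider monotone circuits over $\Bool$.
The upper bound is Theorem~\ref{thmUpper}.
If $D$ is below a fixed constant, the lower bound to be shown is $n^{\Omega(1)}$, and it holds for the system $X_1=c_1$, $X_{i+1}=c_{i+1}X_i$.

Otherwise $d=D\log n$.
Let $B=\lfloor(\log D)/20\rfloor$, and let $r$ be maximal with $N=(B+1)^r\le n^{1/9}$.
Then $N\ge n^{1/9}/(B+1)\ge n^{1/20}\ge2^B$, so Theorem~\ref{thmLower} applies.
Its system has size at most $n$ and priorities at most $2M(Br+1)\le4BD^{1/20}\log n\le d$.
It needs more than $N^w\ge n^{w/20}$ gates, and $w=\Theta(\log D/\log\log D)$. \qed
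\end{proof}

\section{Conclusion}

We have extended the closed form for greatest fixed points over absorptive, fully-continuous semirings to arbitrary nesting.
It shows that the choice of semiring affects the circuit size only by a quadratic number of gates, and that the remaining cost is that of a monotone circuit for a parity game.
This cost is $n^{\Theta(\log D/\log\log D)}$.
The polynomial bound of \cite{Naaf21} therefore extends to $O(\log n)$ priorities and no further, even though parity games can be decided in polynomial time.

The two bounds come from the same trade-off.
A factor of $D^{O(1)}$ in size lets a circuit keep track of a power of $\log D$ comparisons between priorities at once, and not of more.
We have not tried to optimize the constants in the exponent, and the exact constant remains open.
It would also be interesting to know whether the same bound governs the translation of alternating parity automata into weak automata.

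\begin{thebibliography}{99}

\bibitem{AN01}
Arnold, A., Niwi\'nski, D.: Rudiments of $\mu$-Calculus. Elsevier (2001)

\bibitem{ANP21}
Arnold, A., Niwi\'nski, D., Parys, P.: A quasi-polynomial black-box algorithm for fixed point evaluation. In: CSL 2021. LIPIcs, vol.~183, pp. 9:1--9:23 (2021)

\bibitem{CJKLS17}
Calude, C.S., Jain, S., Khoussainov, B., Li, W., Stephan, F.: Deciding parity games in quasipolynomial time. In: STOC 2017, pp. 252--263 (2017)

\bibitem{Comin26}
Comin, C.: Explicit strongly polynomial bounds for mean-payoff and parity games. arXiv:2612.09645 (2026)

\bibitem{CDF19}
Czerwi\'nski, W., Daviaud, L., Fijalkow, N., Jurdzi\'nski, M., Lazi\'c, R., Parys, P.: Universal trees grow inside separating automata: Quasi-polynomial lower bounds for parity games. In: SODA 2019, pp. 2333--2349 (2019)

\bibitem{DGNT21}
Dannert, K., Gr\"adel, E., Naaf, M., Tannen, V.: Semiring provenance for fixed-point logic. In: CSL 2021. LIPIcs, vol.~183, pp. 17:1--17:22 (2021)

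\bibitem{DMRT14}
Deutch, D., Milo, T., Roy, S., Tannen, V.: Circuits for Datalog provenance. In: ICDT 2014, pp. 201--212 (2014)

\bibitem{EJ91}
Emerson, E.A., Jutla, C.S.: Tree automata, mu-calculus and determinacy. In: FOCS 1991, pp. 368--377 (1991)

\bibitem{EKL10}
Esparza, J., Kiefer, S., Luttenberger, M.: Newtonian program analysis. J. ACM \textbf{57}(6), 33 (2010)

\bibitem{FKR25}
Fan, A.Z., Koutris, P., Roy, S.: Circuits and formulas for Datalog over semirings. arXiv:2504.08914 (2025)

\bibitem{FW93}
Fredman, M.L., Willard, D.E.: Surpassing the information theoretic bound with fusion trees. J. Comput. Syst. Sci. \textbf{47}(3), 424--436 (1993)

\bibitem{GGKS18}
Garg, A., G\"o\"os, M., Kamath, P., Sokolov, D.: Monotone circuit lower bounds from resolution. In: STOC 2018, pp. 902--911 (2018)

\bibitem{GLN21}
Gr\"adel, E., L\"ucking, N., Naaf, M.: Semiring provenance for B\"uchi games: Strategy analysis with absorptive polynomials. arXiv:2106.12892 (2021)

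\bibitem{GKT07}
Green, T., Karvounarakis, G., Tannen, V.: Provenance semirings. In: PODS 2007, pp. 31--40 (2007)

\bibitem{HS21}
Hausmann, D., Schr\"oder, L.: Quasipolynomial computation of nested fixpoints. In: TACAS 2021. arXiv:1907.07020

\bibitem{HK99}
Hopkins, M., Kozen, D.: Parikh's theorem in commutative Kleene algebra. In: LICS 1999, pp. 394--401 (1999)

\bibitem{Jur00}
Jurdzi\'nski, M.: Small progress measures for solving parity games. In: STACS 2000. LNCS, vol.~1770, pp. 290--301 (2000)

\bibitem{JL17}
Jurdzi\'nski, M., Lazi\'c, R.: Succinct progress measures for solving parity games. In: LICS 2017 (2017)

\bibitem{JMOT20}
Jurdzi\'nski, M., Morvan, R., Ohlmann, P., Thejaswini, K.S.: A symmetric attractor-decomposition lifting algorithm for parity games. arXiv:2010.08288 (2020)

\bibitem{KW90}
Karchmer, M., Wigderson, A.: Monotone circuits for connectivity require super-logarithmic depth. SIAM J. Discrete Math. \textbf{3}(2), 255--265 (1990)

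\bibitem{LMMPZ22}
Lovett, S., Meka, R., Mertz, I., Pitassi, T., Zhang, J.: Lifting with sunflowers. In: ITCS 2022. LIPIcs, vol.~215 (2022)

\bibitem{Naaf21}
Naaf, M.: Computing least and greatest fixed points in absorptive semirings. In: RAMiCS 2021. Full version: arXiv:2106.00399

\bibitem{RM99}
Raz, R., McKenzie, P.: Separation of the monotone NC hierarchy. Combinatorica \textbf{19}(3), 403--435 (1999)

\bibitem{Raz95}
Razborov, A.A.: Unprovability of lower bounds on circuit size in certain fragments of bounded arithmetic. Izv. Math. \textbf{59}(1), 205--227 (1995)

\bibitem{Sok17}
Sokolov, D.: Dag-like communication and its applications. In: CSR 2017. LNCS, vol.~10304, pp. 294--307 (2017)

\end{thebibliography}

\end{document}
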